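\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.8in,9.3in},centering]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title{Bistability of bar states and dipoles in the Navier--Stokes equation at arbitrarily large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
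\maketitle

\begin{abstract}
We study the two-dimensional Navier--Stokes equation with Kolmogorov's force on the torus $[0,2\pi\delta]\times[0,2\pi]$. For $\delta\le1$ the laminar bar state is known to attract every solution. We prove that for each $\delta>1$ close to $1$, and for all sufficiently small viscosities $\nu$, the equation has two asymptotically stable circles of steady states. One is a bar state carrying thin cat's eyes, whose transverse mode has amplitude asymptotic to an explicit multiple of $(\delta-1)^{2/3}$. The other is close to the symmetric dipole. No symmetry is imposed on the perturbations. Apart from the zero eigenvalue due to translation, both linearizations have spectrum in $\Re\mu<-\nu/2$. Thus an arbitrarily small elongation of the square torus makes bars and dipoles coexist as attractors of the full equation, and neither loses stability as $\nu\to0$. The proof combines averaging along streamlines, including across separatrices, with Arnold's quadratic form.
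\end{abstract}

\section{Introduction}

Our subject is the two-dimensional vorticity equation with Kolmogorov's force,
\begin{equation}\label{NS}
\partial_t\omega+\mathbf u\cdot\nabla\omega=\nu\Delta\omega+\nu\cos y,\qquad \mathbf u=(\partial_y,-\partial_x)(-\Delta)^{-1}\omega,
\end{equation}
for periodic functions of mean zero on $[0,2\pi\delta]\times[0,2\pi]$. The viscosity $\nu$ is small and the aspect ratio $\delta$ is near $1$. When $\delta=1$, every function $a\cos y+b\cos x$ is a steady Euler flow. It is called a bar state if one coefficient vanishes, and a dipole if the two are comparable. We want to know which of these flows the viscosity and the aspect ratio select.

Both states emerge in simulations of decaying turbulence \cite{YMC}. With random forcing, Bouchet and Simonnet \cite{BS} found that on a slightly elongated torus the flow is bistable, and switches at random between a bar and a dipole. Rapid relaxation towards decaying bar states is analyzed in \cite{BW,IMM,LX,WZZ}. Beck, Cooper and Spiliopoulos \cite{BCS} investigated the role of $\delta$ in an eight-mode model of the unforced equation. They showed that the model typically selects a dipole if $\delta=1$ and a bar state if $\delta\ne1$. Their reduction is valid for amplitudes $O(\nu)$, so it does not reach large Reynolds numbers. The force in \eqref{NS} keeps the flow from decaying, and turns selection at large Reynolds number into a question about attractors.

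That question goes back to Kolmogorov's seminar; see \cite{Ar91}. The bar state $\omega=\cos y$ always solves \eqref{NS}. It attracts all solutions if $\delta\le1$ \cite{Yu,Ma}, and it is unstable if $\delta>1$ and $\nu$ is small \cite{MS}. Steady states bifurcate from it \cite{Yu}, supercritically when $\delta$ is near $1$ \cite{MM}. Okamoto and Sh\=oji \cite{OS} followed the branch numerically and discovered turning points, and Okamoto \cite{Ok} gave a formal expansion about the dipole $(\cos x+\cos y)/2$. Chen, Fei, Gao, Lin and Liu \cite{CFGLL} recently located the fold near this dipole, classified the steady states at its scale, and proved that at least three non-laminar steady states coexist. Two of these are the branches constructed by Gao and Lin for fixed $\delta$ near $1$, as described in \cite{CFGLL}. These are results on the steady equation. We know of no earlier proof that a non-laminar steady state of \eqref{NS} remains stable as $\nu\to0$ with $\delta$ fixed.

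Our main result, Theorem \ref{main}, shows that two of them do. For each $\delta>1$ close to $1$ and \emph{every} sufficiently small $\nu$, there are steady states
\[
\omega_B\approx\cos y+\mathrm{const}\,(\delta-1)^{2/3}\cos(x/\delta),\qquad
\omega_D\approx\tfrac12\bigl(\cos(x/\delta)+\cos y\bigr),
\]
and both are linearly and nonlinearly stable, up to translation in $x$, against all small perturbations. So as $\delta$ passes through $1$, a single globally attracting bar is replaced by coexisting attractors of bar and dipole type. This is a deterministic counterpart of the bistability seen in \cite{BS}. It also shows that in Kolmogorov's own example, on tori where the laminar flow is unstable, one-dimensional attractors survive at all large Reynolds numbers. The strong form of Kolmogorov's conjecture reported in \cite{Ar91}, that the dimensions of all minimal attractors grow without bound, therefore fails there.

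In \S\ref{S:av} we average along streamlines. The limiting equation is the condition of Prandtl and Batchelor \cite{Ba}, and the averaged operator is that of Freidlin and Wentzell \cite{FW}. What we need beyond this is strong convergence of the first corrector in the presence of separatrices. In \S\ref{S:sym} we work on the square torus and prove that any neutral Euler oscillation about the dipole loses more to viscosity than it gains from the force. This spares us from deciding whether such oscillations exist. In \S\ref{S:asym} we state the theorem and construct the two states. The existence of the dipole and its quadratic relation to the aspect ratio are known from \cite{CFGLL}, where the symmetry $x\leftrightarrow y$ is also exploited. We include a short construction because we need its estimates. Stability is proved in \S\ref{S:stab}, using the quadratic form of Arnold \cite{Ar66}, which Gallay and \v Sver\'ak \cite{GS} applied to viscous radial vortices. One Fourier computation is deferred to the appendix.

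The result is local in phase space. The basins of attraction that we obtain may depend on $\nu$, and we do not exclude further attractors. The range of $\delta$ and the threshold for $\nu$ come from compactness and are not explicit.

\section{Streamline Averaging}\label{S:av}

Replace $x$ by $\delta x$ and $t$ by $t/\nu$, and put
\[
\ep=1-\delta^{-2},\qquad R=(\delta\nu)^{-1},\qquad A=-(1-\ep)\partial_x^2-\partial_y^2,\qquad\{f,g\}=f_yg_x-f_xg_y .
\]
Then \eqref{NS} becomes, on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$,
\begin{equation}\label{eq}
\partial_t\omega+R\{\psi,\omega\}+A\omega=\cos y,\qquad A\psi=\omega .
\end{equation}
Integrals over $\mathbb T^2$ use the probability measure. We write $\ip fg=\int f\bar g$ and $(f,g)_A=\ip{Af}g$, with norms $\|\cdot\|$ and $\|\cdot\|_A$. A product of two gradients means $\nabla f\cdot\nabla g=(1-\ep)f_xg_x+f_yg_y$. The integral $\int f\{g,h\}$ is invariant under cyclic permutations.

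The \emph{low} modes are $\cos x,\sin x,\cos y,\sin y$. The remaining nonconstant modes are \emph{high}, and $f^\sharp$ is the high part of $f$. On high functions $A\ge2-\ep$. The words \emph{even} and \emph{odd}, used alone, refer to $z=(x,y)\mapsto-z$. Equation \eqref{eq} commutes with this map and with the involution
\[
\cT f(x,y)=-f(\pi-x,y+\pi).
\]
We set
\[
\psi_0=\tfrac12(\cos x+\cos y),\qquad e=\tfrac12(\cos y-\cos x).
\]
Throughout, $\ep\ge0$ is small. Implicit constants are independent of $\ep$ and $R$ unless we say otherwise. The symbol $o(\cdot)$ refers to $\ep\to0$, uniformly in $R\ge R_0(\ep)$, where $R_0(\ep)$ is enlarged as needed. We pass to subsequences without comment.

\begin{Definition}
Fix a small absolute constant $\kappa$. Let $\psi\in C^2$ be real, even and of mean zero. It is of type B if $\psi=a\cos y+b\cos x+\varphi$ with $|a-1|\le\kappa$, $0<b\le\kappa$ and $\|\varphi\|_{C^2}\le\kappa b$; then we put $\ell=\sqrt b$. It is of type D if $\|\psi-\psi_0\|_{C^2}\le\kappa$; then we put $\ell=1$.
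\end{Definition}

Let $\Phi_t$ be the flow of $(\psi_y,-\psi_x)$. Write $\oint_sf=(4\pi^2)^{-1}\int_{\psi=s}f\,dt$, so that $\int Z(\psi)f=\int Z(s)\oint_sf\,ds$. Define
\[
T(s)=\oint_s1,\qquad D(s)=\oint_s|\nabla\psi|^2=\int_{\psi>s}A\psi,\qquad V(s)=\min\bigl(|\{\psi>s\}|,|\{\psi<s\}|\bigr).
\]

\begin{Lemma}\label{geom}
A function of either type has four critical points, all nondegenerate: a maximum at $(0,0)$, a minimum at $(\pi,\pi)$, and saddles at $z_1=(0,\pi)$ and $z_2=(\pi,0)$. Each regular level is one periodic orbit, or two orbits exchanged by $z\mapsto-z$. Call the critical values $s_+,s_-,s_1,s_2$, and set
\[
\sigma(s)=\min(s_+-s,s-s_-),\qquad\rho=(\sigma+\ell^2)^{1/2},\qquad\Lambda(s)=1+\log_+\frac{\ell^2}{\min_i|s-s_i|}.
\]
Then
\begin{equation}\label{geo}
D\asymp V\asymp\sigma/\rho,\qquad T\lesssim\Lambda/\rho,\qquad|\nabla\psi|^2\lesssim\sigma(\psi).
\end{equation}
In particular $\|\Lambda(\psi)\|_{L^q}\lesssim1$ for each $q<\infty$.
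\end{Lemma}

\begin{proof}
The four points are critical because $\psi$ is even. In type D, $\psi$ is $C^2$ close to the Morse function $\psi_0$. In type B, the functions
\begin{equation}\label{layer}
b^{-1}\bigl(s_+-\psi(x,\ell\hat y)\bigr),\qquad b^{-1}\bigl(\psi(\pi+x,\pi+\ell\hat y)-s_-\bigr)
\end{equation}
are $C^2$ close on $|\hat y|\le10$ to the pendulum energy $H=\hat y^2/2+1-\cos x$. These two strips contain the levels with $\sigma\le10b$. Each other level consists of two graphs over $x$, on which $|\psi_y|\gtrsim\rho$. Hence there are no other critical points.

Near a nondegenerate extremum the period is bounded. Near a nondegenerate saddle, the part of a level at distance between $r$ and $2r$ has length $O(r)$ and speed $\gtrsim r$, so it is crossed in time $O(1)$. Summing over dyadic $r$, in the variables \eqref{layer} for type B, gives the bound on $T$. Integrating that bound gives $D\lesssim V\lesssim\sigma/\rho$.

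Since $s_+-\psi\lesssim\ell^2x^2+y^2$, and similarly at the minimum, $V\gtrsim\sigma/\rho$. Where $\sigma(\psi)\le1/4$ we have $|A\psi|\gtrsim1$, so $D\gtrsim V$ for $\sigma\le1/4$. For $\sigma\ge1/4$ the bound $D\gtrsim1$ follows by comparison with $\cos y$ or $\psi_0$. The gradient bound holds because $s_+-\psi$ and $\psi-s_-$ are nonnegative and bounded in $C^2$.

By Morse theory, a level between the saddle values consists of two noncontractible circles, and the other regular levels are connected. The map $z\mapsto-z$ commutes with $\Phi_t$ and reverses homology classes, so it exchanges the two circles.
\end{proof}

Consequently an even $k\in L^2$ with $\{\psi,k\}=0$ is a function of $\psi$. Let $Pf=(T^{-1}\oint f)(\psi)$ be the average over levels, a contraction on every $L^q$. Let $\cV$ be the space of $H^1$ functions $Z(\psi)$ of mean zero; their norm is given by $\|Z(\psi)\|_A^2=\int|Z'|^2D\,ds$. For $f$ of mean zero, define $Gf$, also of mean zero, by
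\begin{equation}\label{G}
Gf=Z(\psi),\qquad Z'(s)=\frac1{D(s)}\int_{\psi>s}f .
\end{equation}
For $f\in L^2$ this is the element of $\cV$ with $(Gf,\zeta)_A=\ip f\zeta$ for all $\zeta\in\cV$. Hence $P(f-AGf)=0$, and $\Pi=GA$ is the $A$-orthogonal projection onto $\cV$.

\begin{Lemma}\label{proj}
In \eqref{G} we have $|Z'|\lesssim\|f\|_\infty$, and $\|Gf\|_{W^{2,q}}\lesssim\|f\|_{L^p}$ for $1<q<p$, $p\ge2$. The projection $\Pi$ is uniformly bounded from $H^2$ to $W^{1,4}$, and from $L^q$ to $L^2$ for each $q>2$. In these spaces it depends strongly continuously on $(\ep,\psi)\in\mathbb R\times C^2$.
\end{Lemma}

\begin{proof}
As $D\asymp V$, $|Z'(s)|$ is bounded by a multiple of the average of $|f|$ over the smaller of $\{\psi>s\}$ and $\{\psi<s\}$. This gives the first bound. With area as the variable, Hardy's inequality gives $\|Z'(\psi)\|_{L^p}\lesssim\|f\|_{L^p}$.

The function $Z'$ is locally absolutely continuous on $(s_-,s_+)$, with $DZ''=\oint(Z'A\psi-f)$. By \eqref{geo},
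\[
|AGf|=\bigl|Z'A\psi-Z''|\nabla\psi|^2\bigr|\lesssim\Lambda(\psi)\bigl(|Z'(\psi)|+|Pf|\bigr).
\]
There is no singular part at the two extrema, because $Gf\in H^1$. H\"older's inequality now gives the $W^{2,q}$ bound.

The bounds on $\Pi$ follow by Sobolev embedding and from $\ip{\Pi f}\phi=\ip f{AG\phi}$. For smooth $f$, the derivative in \eqref{G} is bounded and, locally uniformly in $s$, continuous in $(\ep,\psi)$. Strong continuity follows by density.
\end{proof}

We now freeze the velocity in the steady equation. Let $\Theta$ be the solution of mean zero of $A\Theta+R\{\psi,\Theta\}=\cos y$, and put
\begin{equation}\label{defs}
F(\psi)=G\cos y,\qquad r=\Theta-F(\psi),\qquad\chi=Rr,\qquad S=\cos y-AF(\psi).
\end{equation}
The function $S$ is even, lies in every $L^q$ with $q<\infty$, and satisfies $PS=0$. It therefore has zero mean on each regular orbit. If $t_z$ is the period of $z$, the even function
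\[
\eta(z)=\frac1{t_z}\int_0^{t_z}t\,S(\Phi_tz)\,dt
\]
satisfies $\{\psi,\eta\}=S$, $P\eta=0$ and $|\eta|\lesssim T(\psi)P|S|$.

\begin{Lemma}\label{cell}
Fix $\ep$. Let $\psi$ range over a set of functions of one type that is bounded in $W^{3,4}$ and has $\ell$ bounded below. Then, uniformly on this set,
\[
\|r\|_{H^2}\to0,\qquad\|\chi-(1-\Pi)\eta\|\to0\qquad\text{as }R\to\infty .
\]
\end{Lemma}

\begin{proof}
Here constants may depend on the set. We first show that $S$ and $\eta$ are bounded in $H^\beta$ for some $\beta>0$. Consider the region where $\psi$ is at distance at least $\lambda$ from its critical values. There $t_z\lesssim\log(1/\lambda)$, so $D\Phi_t$ is bounded by a power of $1/\lambda$ for $0\le t\le t_z$. Differentiating $\Phi_{t_z}z=z$ gives the same for $\nabla t_z$. Since $A\psi\in C^{1/2}$, the formulas for $F''$, $S$ and $\eta$ give local $C^{1/2}$ bounds $C\lambda^{-N}$ in this region, for some $N\ge1$. Its complement has measure $O(\lambda^{1/2})$, and $S,\eta$ are bounded in $L^4$. Taking $\lambda=|z'|^{1/(4N)}$, we see that translation by $z'$ changes $S$ and $\eta$ in $L^2$ by at most a positive power of $|z'|$. This proves the claim.

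Next, $Ar+R\{\psi,r\}=S$. Test this with $r$, using $S=\{\psi,\eta\}$ and $\ip\eta S=0$, and then with $Ar$. The results are
\[
R\|r\|_A^2=\ip\eta{Ar},\qquad\|Ar\|^2\le\ip S{Ar}+CR\|r\|_A^2=\ip{S+C\eta}{Ar}.
\]
Thus $\|Ar\|\lesssim1$ and $\|r\|_A\lesssim R^{-1/2}$. Using the $H^\beta$ bounds in the second inequality, $\|Ar\|^2\lesssim\|r\|_{H^{2-\beta}}\lesssim R^{-\beta/2}$.

The even function $\chi'=\chi-P\chi-\eta$ satisfies $P\chi'=0$ and $\{\psi,\chi'\}=-Ar$. So $|\chi'|\lesssim T(\psi)P|Ar|$, and $\|\chi'\|_{L^q}\lesssim R^{-\beta/4}$ for every $q<2$. Also $\|\chi'\|_{L^4}\lesssim R$. By interpolation, $\chi'\to0$ in $L^q$ for some $q>2$. Finally, testing the equation for $r$ with $\cV$ gives $\Pi\chi=0$. Since $\Pi P\chi=P\chi$, we conclude that $\chi=(1-\Pi)(\eta+\chi')$.
\end{proof}

\section{Symmetric Torus}\label{S:sym}

In this section $\ep=0$ and $\cD=\{\psi_0,\cdot\}$. With $X=(x+y)/2$ and $Y=(x-y)/2$ we have $\psi_0=\cos X\cos Y$ and $e=\sin X\sin Y$. The flow is $\dot X=\frac12\cos X\sin Y$, $\dot Y=-\frac12\sin X\cos Y$. Okamoto's corrector \cite{Ok,CFGLL},
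\[
\chi_0=\log|\cos Y|-\log|\cos X|,
\]
solves $\cD\chi_0=e$. The quarter turn $(x,y)\mapsto(-y,x)$ preserves $\psi_0$, $A$ and the bracket, and changes the signs of $e$ and $\chi_0$. It moves each regular orbit along itself by a quarter period. On the level $s$ this time is $2K$, where $K$ is the complete elliptic integral of the first kind with modulus $\sqrt{1-s^2}$.

For complex $w\in H^1$ of mean zero, let $p=A^{-1}w$ and $h=w-p$, and define
\begin{equation}\label{NC}
\cN(w)=\|\nabla w\|^2-\|w\|^2-\tfrac12\ip wh=\|\nabla h\|^2+\tfrac12\ip wh,\qquad\cC(w)=\Re\int\chi_0\{\bar h,p\}.
\end{equation}
The form $\cN(w)\asymp\|\nabla w^\sharp\|^2$ will measure damping in excess of the rate $1/2$, and $\cC$ will measure the effect of the force. Since $\|\nabla p\|_\infty\lesssim\|w\|_{L^4}$, the form $\cC$ is weakly sequentially continuous on $H^1$, and $|\cC(w)|\lesssim\|\nabla w\|^{3/2}\|w\|^{1/2}$.

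\begin{Proposition}\label{square}
Let $w\in H^1$ be nonzero and of mean zero, and let $\Omega\in\mathbb R$.
\begin{itemize}
\item[(a)] If $w$ is even, $\Omega\ne0$ and $\rmi\Omega w+\cD h=0$, then $\cN(w)+\cC(w)>0$.
\item[(b)] If $w$ is odd and high, and $\rmi\Omega w+\cD h=c\cdot\nabla\psi_0$ with $c\in\mathbb C^2$, then $\Omega\ne0$ and $\cN(w)+\cC(w)>|\ip{c\cdot\nabla\chi_0}w|$.
\end{itemize}
\end{Proposition}

\begin{proof}
Part (b) is proved in the appendix. In (a), $h\ne0$, so $\ip wh>0$. It suffices to show that $|\cC(w)|\le\|\nabla h\|^2$.

Because $\cD h\in H^1$, the map $t\mapsto h\circ\Phi_t$ is differentiable in $H^1$. The flow preserves the bracket, so
\[
\cD\{\bar h,h\}=\{\cD\bar h,h\}+\{\bar h,\cD h\}=-2\rmi\Omega\Re\{\bar h,p\}.
\]
Multiply by $\chi_0$ and integrate by parts on each orbit. This gives $2\rmi\Omega\,\cC(w)=\int e\{\bar h,h\}$. Split $w=w_++w_-$ and $h=h_++h_-$ according to the eigenvalues $\pm1$ of the quarter turn. Only the cross terms survive in the integral, and $|\nabla e|\le1/\sqrt2$. Hence
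\[
|\cC(w)|\le\frac{\|h_+\|\,\|\nabla h_-\|}{\sqrt2\,|\Omega|}.
\]
Since $2\|\nabla h_+\|\|\nabla h_-\|\le\|\nabla h\|^2$, it remains to prove that
\begin{equation}\label{goal}
\|h_+\|\le2\sqrt2\,|\Omega|\,\|\nabla h_+\| .
\end{equation}

We have $\cD h_+=-\rmi\Omega w_+$. Thus $w_+$ has zero mean on orbits, and in particular it is orthogonal to $\psi_0$. It is therefore high. Along an orbit $h_+$ has period $2K$, so Wirtinger's inequality gives
\begin{equation}\label{wirt}
\tfrac12\|w_+\|^2\le\ip{w_+}{h_+}\le\frac{|\Omega|}\pi\int K|w_+|^2 .
\end{equation}
The power series of $K$ and the bound $4^{-n}\binom{2n}n\le(\pi n)^{-1/2}$ give
\[
K\le\frac\pi2-\log|\psi_0|=\frac\pi2+2\log2+U'(X)+U'(Y),\qquad U(X)=\sum_{n\ge1}\frac{(-1)^n\sin2nX}{2n^2}.
\]
The extrema of $U$ occur where $|\cos X|=1/2$, so $2\|U\|_\infty=\sum n^{-2}\sin(n\pi/3)=1.0149\ldots$ Integrate by parts, and use $\|w_+\|\le\|\nabla w_+\|/\sqrt2$ and $\|\partial_Xw_+\|+\|\partial_Yw_+\|\le2\|\nabla w_+\|$. We obtain
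\[
\int K|w_+|^2\le(2.10+2.04)\|w_+\|\|\nabla w_+\|\le\sqrt2\,\pi\|w_+\|\|\nabla w_+\| .
\]
With \eqref{wirt}, this is \eqref{goal} for $w_+$ in place of $h_+$. The multiplier $1-A^{-1}$ increases with the frequency, so it does not decrease the ratio $\|\nabla f\|/\|f\|$. This proves \eqref{goal}.
\end{proof}

\section{Asymmetric Torus}\label{S:asym}

With the pendulum energy $H$ on $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$, define
\[
I_j(E)=\iint_{H<E}\cos^jx\,dx\,d\hat y,\qquad n=\frac{I_1}{I_0},\qquad m_0=\frac1{2\pi^2}\int_0^\infty\frac{I_1^2}{I_0}\,dE\in(0,\infty).
\]
The integrand is $O(E^{-3/2})$ at infinity. An integral of the same kind appears in Rutherford's theory of magnetic islands \cite{Ru}.

\begin{Theorem}\label{main}
There is $\delta_0>1$ such that for every $\delta\in(1,\delta_0)$ there is $\nu_0(\delta)>0$ with the following property. For each $0<\nu<\nu_0(\delta)$, equation \eqref{NS} has smooth steady states $\omega_B$ and $\omega_D$ such that:
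\begin{itemize}
\item[(i)] As $\ep=1-\delta^{-2}\to0$, in the supremum norm and uniformly in $\nu<\nu_0(\delta)$,
\[
\omega_B=\cos y+\Bigl(\frac\ep{2m_0}\Bigr)^{2/3}\cos\frac x\delta+o(\ep^{2/3}),\qquad\omega_D=\frac12\Bigl(\cos\frac x\delta+\cos y\Bigr)+O(\ep^{1/2}).
\]
\item[(ii)] At either state $\omega$, the linearization of \eqref{NS} on the whole space of $L^2$ functions of mean zero has $0$ as an algebraically simple eigenvalue, with eigenfunction $\partial_x\omega$. The rest of its spectrum lies in $\Re\mu<-\nu/2$.
\item[(iii)] Both states are Lyapunov stable in $H^1$. Every solution that starts sufficiently close to one of them in $H^1$ converges exponentially to one of its translates in $x$.
\end{itemize}
\end{Theorem}

This section proves (i), in the variables of \eqref{eq}. Parts (ii) and (iii) are proved in \S\ref{S:stab}.

Let $\psi=a\cos y+b\cos x+\varphi$ be of type B or D and $\cT$-invariant, with $\varphi$ high. Using the $\Pi$ and $r$ that belong to $\psi$, define a high function $\tilde\varphi$ and a function $\tilde g$ by
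\begin{equation}\label{frozen}
(A-1)\tilde\varphi=\tilde g^\sharp,\qquad\tilde g=\Pi(\cos y-\psi+\varphi-\tilde\varphi)+r .
\end{equation}
This has the form $(A-1)\tilde\varphi+(\Pi\tilde\varphi)^\sharp=f^\sharp$. Testing with $A\tilde\varphi$, and then using Lemma \ref{proj}, gives
\begin{equation}\label{lin}
\|\tilde\varphi\|_{H^2}\lesssim\|f^\sharp\|,\qquad\|\tilde\varphi\|_{W^{3,4}}\lesssim\|f^\sharp\|_{W^{1,4}} .
\end{equation}
By the Fredholm alternative there is a unique solution, and it is even and $\cT$-invariant. Suppose that $\tilde\varphi=\varphi$ and that the low part of $\tilde g+\ep b\cos x$ vanishes. Then $(A-1)\psi=\tilde g=\Theta-\psi$, so $A\psi$ is a steady state of \eqref{eq}. It is smooth by elliptic regularity.

In each case we shall parametrize $(a,b)$ by a rectangle, and let $\varphi$ range over a closed bounded convex set $\cK\subset W^{3,4}$ of even, $\cT$-invariant high functions. We shall write the condition on the low modes as $J_1=J_2=0$, and check two facts: $\tilde\varphi\in\cK$, and $J_i$ has opposite signs at the two ends of the range of the $i$th parameter. A steady state then exists. To see this, replace $\varphi$ by $\tilde\varphi$, add $\pm J_i$ to the $i$th parameter with the sign that points inwards at the ends, and project back onto the rectangle. This map is continuous on a convex set that is compact in the $C^2$ topology. Schauder's theorem gives a fixed point, and there $J_1=J_2=0$. By Lemma \ref{cell} we may assume $\|r\|_{H^2}\le\ep^2$ throughout.

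\begin{Proposition}\label{bar}
For small $\ep>0$ and $R\ge R_0(\ep)$ there is an even, $\cT$-invariant steady state of type B with
\begin{equation}\label{barest}
|a-1|\lesssim\ep^{7/6},\qquad2m_0\ell^3=\ep+o(\ep),\qquad\|\varphi\|_{W^{3,4}}\lesssim\ell^3,\qquad\|\varphi\|_{H^2}\lesssim\ell^4|\log\ell| .
\end{equation}
\end{Proposition}

\begin{proof}
Let $a=(1+\tau)^{-1}$ with $|\tau|\le\ep^{7/6}$, let $1/2\le2m_0b^{3/2}/\ep\le2$, and define $\cK$ by $\|\varphi\|_{W^{3,4}}\le M\ep$. Write $G\cos x=Z_B(\psi)$. The levels with $\sigma\ge10b$ are graphs of slope $O(b/\rho)$, so for them $\int_{\psi>s}\cos x=O(b/\rho)$. Also, both functions in \eqref{layer} converge to $H$ in $C^2_{\rm loc}$. Therefore
\begin{equation}\label{ZB}
|Z_B'|\lesssim\frac{\ell^2}{\rho^2},\qquad Z_B'(s_\pm\mp bE)\to n(E),\qquad\frac{D(s_\pm\mp bE)}\ell\to\frac{I_0(E)}{4\pi^2}.
\end{equation}
With \eqref{geo} and dominated convergence, this gives
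\[
\|G\cos x\|_{W^{1,\infty}}\lesssim\ell,\qquad\|G\cos x\|_\infty\lesssim\ell^2|\log\ell|,\qquad\ip{G\cos x}{\cos x}=\int Z_B'^2D\,ds=m_0\ell^3+o(\ell^3).
\]
Since $\cos y=(1+\tau)(\psi-b\cos x-\varphi)$,
\[
\tilde g=\tau\psi-(1+\tau)(1-\ep)b\,G\cos x-\Pi(\tau\varphi+\tilde\varphi)+r .
\]
By \eqref{lin}, $\tilde\varphi$ satisfies the last two bounds in \eqref{barest}, with constants independent of $M$ once $\ep$ is small. So $\tilde\varphi\in\cK$ if $M$ is large. Using $\ip{\Pi f}{\cos x}=\ip{Af}{G\cos x}$, we find
\[
J_1:=\ip{\tilde g}{\cos y}=\tfrac12a\tau+O(\ell^4|\log\ell|),\qquad J_2:=\ip{\tilde g}{\cos x}+\tfrac12\ep b=b\bigl(\tfrac12\ep-m_0\ell^3+o(\ep)\bigr).
\]
Both change sign as required, and $J_2=0$ gives the relation between $\ell$ and $\ep$.
\end{proof}

Call $f$ \emph{symmetric} if $f(x,y)=f(y,x)$, and write $f=f_{\rm s}+f_{\rm a}$ for the symmetric and antisymmetric parts. Functions of $\psi_0$ are symmetric. Objects that belong to $\psi_0$ and $\ep=0$ carry the index $0$.

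\begin{Proposition}\label{dip}
There is a constant $m_1>0$ such that, for small $\ep>0$ and $R\ge R_0(\ep)$, there is an even, $\cT$-invariant steady state with
\begin{equation}\label{dipest}
\|\psi-\psi_0\|_{W^{3,4}}\lesssim\sqrt\ep,\qquad\|\psi_{\rm a}-de\|_{W^{3,4}}=o(\sqrt\ep),\qquad d<0,\qquad8m_1d^2=\ep+o(\ep).
\end{equation}
\end{Proposition}

\begin{proof}
We first study $Ge=Z_D(\psi)$. The functions $\psi_{(\lambda)}=\psi_{\rm s}+\lambda\psi_{\rm a}$, $|\lambda|\le1$, are of type D and have the same extreme values. Exchanging $x$ and $y$ turns $\psi_{(1)}$ into $\psi_{(-1)}$ and $e$ into $-e$. Hence, for almost every $s$,
\[
\int_{\psi>s}e=\frac12\int_{-1}^1\oint_{\psi_{(\lambda)}=s}\psi_{\rm a}e\;d\lambda .
\]
Since $e$ vanishes to second order at the extrema, $|e|\lesssim\sigma(\psi_{(\lambda)})$. Thus
\begin{equation}\label{ZD}
|Z_D'(s)|\lesssim\|\psi_{\rm a}\|_\infty\int_{-1}^1\Lambda_{(\lambda)}(s)\,d\lambda ,
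\end{equation}
and the integral is bounded in every $L^q(ds)$, $q<\infty$. Suppose that $\ep\to0$, $\psi\to\psi_0$ in $C^2$, and $\psi_{\rm a}/\sqrt\ep\to f$ uniformly. Then
\begin{equation}\label{ZDlim}
\ep^{-1/2}Z_D'(s)\to D_0(s)^{-1}\oint_{\psi_0=s}fe
\end{equation}
locally uniformly on $0<|s|<1$. By \eqref{ZD}, both $Ge/\sqrt\ep$ and $\Pi e/\sqrt\ep$ converge in $W^{1,4}$ to the corresponding function of $\psi_0$.

Let $\xi$ be this limit for $f=e$. Let $\hat\varphi$ be the high solution of $(A_0-1)\hat\varphi+(\Pi_0\hat\varphi)^\sharp=\xi^\sharp$. Then $\xi-\Pi_0\hat\varphi=c_0\psi_0+g_0$, where $c_0$ is a constant and $g_0=(A_0-1)\hat\varphi\in\cV_0$. Define
\[
m_1=(g_0,\xi)_{A_0}=\|g_0\|_{A_0}^2+((A_0-1)\hat\varphi,\hat\varphi)_{A_0}\ge0 .
\]
If $m_1=0$, then $\xi$ is a multiple of $\psi_0$. But its profile has derivative $\oint e^2/D_0$, which is positive and tends to $0$ as $s\to1$. So $m_1>0$.

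Now take $\psi=(1+\tau)^{-1}\psi_0+de+\varphi$ with
\[
|\tau|\le M\sqrt\ep,\quad d<0,\quad\tfrac12\le8m_1d^2/\ep\le2,\quad\|\varphi\|_{W^{3,4}}\le M\sqrt\ep,\quad\|\varphi_{\rm a}\|_{W^{3,4}}\le\sqrt\ep .
\]
Since $\cos y=\psi_0+e$,
\[
\tilde g=\tau\psi+\bigl(1-(1+\tau)d\bigr)\Pi e-\Pi(\tau\varphi+\tilde\varphi)+r .
\]
By \eqref{lin} and \eqref{ZD}, $\|\tilde\varphi\|_{W^{3,4}}\le M\sqrt\ep$ if $M$ is large and $\ep$ is small. By \eqref{ZDlim}, \eqref{lin} and the strong continuity of $\Pi$, every sequence with $\ep\to0$ has a subsequence along which $\tilde\varphi/\sqrt\ep$ converges in $W^{3,4}$ to a symmetric function. So the supremum $\kappa_\ep$ of $\|\tilde\varphi_{\rm a}\|_{W^{3,4}}/\sqrt\ep$ tends to zero. Define $\cK$ by the above bounds and $\|\varphi_{\rm a}\|_{W^{3,4}}\le\kappa_\ep\sqrt\ep$. Then $\tilde\varphi\in\cK$, and for $\varphi\in\cK$ we have, in $H^1$,
\[
Ge=d\xi+o(\sqrt\ep),\qquad\tilde g=(\tau+c_0d)\psi_0+dg_0+o(\sqrt\ep).
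\]
Since $\tilde g-r\in\cV$, we have $\ip{\tilde g}e=(\tilde g,Ge)_A+O(\ep^2)$. Also $b\to1/2$ and $\ip{\cos x}e=-1/4$. Therefore
\begin{align*}
J_1&:=\ip{\tilde g+\ep b\cos x}{\psi_0}=\tfrac14(\tau+c_0d)+o(\sqrt\ep),\\
J_2&:=\ip{\tilde g+\ep b\cos x}e-4d\ip{\psi_0}\xi J_1=m_1d^2-\tfrac18\ep+o(\ep).
\end{align*}
For large $M$ both change sign as required.
\end{proof}

These two propositions prove Theorem \ref{main}(i). From now on we call the two states \emph{the bar} and \emph{the dipole}. For them $\omega=F(\psi)+\chi/R$. If $\ep$ is fixed and $R\to\infty$, a subsequence of $\psi$ converges in $C^2$, and $\omega$ converges weakly in $H^2$. We call the limit a \emph{limit state}. It satisfies \eqref{barest} or \eqref{dipest}, and $\omega=A\psi=F(\psi)$.

For steady states and limit states alike, put
\[
v=A\psi-\cos y,\qquad\gamma(s)=F(s)-s,\qquad\vartheta=v+\gamma'(\psi)A\psi .
\]
We omit the argument $\psi$ of $F'$ and $\gamma'$ in integrals over $\mathbb T^2$. From \eqref{G} and \eqref{defs},
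\begin{equation}\label{ids}
\gamma(\psi)=-Gv,\qquad D\gamma''=\oint\vartheta,\qquad S=-v+AGv=-\vartheta+\gamma''|\nabla\psi|^2 .
\end{equation}

\begin{Lemma}\label{est}
In both cases,
\begin{equation}\label{common}
\|\gamma'\|_\infty+\|\nabla\gamma'(\psi)\|_{L^{5/2}}=o(1),\qquad D^{-1}\Bigl(\oint|\vartheta|\Bigr)^2\lesssim\ell^4\Lambda^2\rho^{-2}\sigma^{-1/2}.
\end{equation}
For the bar, $\|\chi\|\lesssim\ell$ and, uniformly,
\begin{equation}\label{gb}
v=b\cos x+o(\ell^3),\qquad\gamma'=-bZ_B'+o(\ell^3).
\end{equation}
In particular $\|\gamma'\|_\infty\lesssim\ell^2$, $\|\gamma'(\psi)\|_{L^1}\lesssim\ell^3$ and $\int\gamma'^2ds\lesssim\ell^6$.

For the dipole, $\|\chi-\chi_0\|=o(1)$, $\|\gamma'(\psi)\|\lesssim\sqrt\ep$, $\|\gamma'\|_\infty\lesssim\sqrt\ep|\log\ep|$, and
\begin{equation}\label{key}
\int Z'(\psi)e^2=d^{-1}\ip{Z(\psi)}e+o(\|Z(\psi)\|_A)\qquad\text{uniformly for }Z(\psi)\in\cV .
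\end{equation}
\end{Lemma}

\begin{proof}
For the bar, interpolation in \eqref{barest} gives $\|A\varphi\|_\infty=o(\ell^3)$. This proves \eqref{gb}, by Lemma \ref{proj}. The bounds on $\gamma'$ follow from \eqref{ZB} and \eqref{geo}. Moreover $\|\eta\|_{L^3}\lesssim\ell^{-1}\|S\|_{L^4}\lesssim\ell$, so $\|\chi\|\lesssim\ell$ by Lemma \ref{cell}.

For the dipole, $v=-e+O(\sqrt\ep)$, so $\gamma'=Z_D'+O(\sqrt\ep)$. The two bounds on $\gamma'$ follow from \eqref{ZD}, because the saddle values of $\psi_{(\lambda)}$ are affine in $\lambda$ with slopes of size $\sqrt\ep$. By \eqref{ZD} and \eqref{ZDlim}, $d^{-1}Z_D'-D^{-1}\oint e^2\to0$ in $L^2(D\,ds)$, which is \eqref{key}.

In both cases $\|v\|_{C^{1/2}}\lesssim\ell^2$. The function $v+\gamma'(s)A\psi$ has mean zero on $\{\psi>s\}$ and on $\{\psi<s\}$. One of these sets has diameter $O(\sqrt\sigma/\rho)$, so $|\vartheta|\lesssim\ell^2(\sigma/\rho^2)^{1/4}$ on the level $s$. With \eqref{geo} and \eqref{ids}, this gives the second bound in \eqref{common}, and also
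\begin{equation}\label{g2}
|\gamma''|\lesssim\ell^{3/2}\Lambda\sigma^{-3/4},\qquad\|\nabla\gamma'(\psi)\|_{L^3}\lesssim\ell .
\end{equation}
This completes the case of the bar.

For the dipole, $\vartheta\to-e$ uniformly, and $e$ has zero mean on the orbits of $\psi_0$. So $\gamma''\to0$ and $S\to e$, locally uniformly away from the critical levels. With \eqref{g2}, this proves the first bound in \eqref{common}. It also shows that $\eta\to\chi_0$ almost everywhere, since $\chi_0$ is the solution of $\cD\chi_0=e$ with zero mean on orbits. As $\eta$ is bounded in $L^4$, the convergence holds in $L^3$. The quarter turn shows that $\Pi_0\chi_0=0$. Lemmas \ref{proj} and \ref{cell} now give $\chi\to\chi_0$ in $L^2$.
\end{proof}

\section{Stability Analysis}\label{S:stab}

For a complex function $w$ of mean zero, set
\[
p=A^{-1}w,\qquad k=w-F'(\psi)p,\qquad h=k/F'(\psi).
\]
The linearization of \eqref{eq} is
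\begin{equation}\label{L}
Lw=-Aw-R\{\psi,w\}-R\{p,\omega\}=-Aw-R\{\psi,k\}-\{p,\chi\}.
\end{equation}
It has compact resolvent and preserves parity. Arnold's form and its dissipation are
\[
\cQ(w)=\ip wh=\ip w{(1-A^{-1})w}-\int\frac{\gamma'}{F'}|w|^2,\qquad\cE(w)=\Re(w,h)_A+\Re\int\chi\{\bar h,p\}.
\]
Since $\ip{\{\psi,k\}}{k/F'}$ is purely imaginary, the large term drops out of the real part:
\begin{equation}\label{energy}
\Re\ip{(\mu-L)w}h=\Re\mu\,\cQ(w)+\cE(w).
\end{equation}
By Lemma \ref{est}, $h$ differs from the function $h$ of \S\ref{S:sym} by $o(\|w\|_A)$ in $H^1$. Hence, with the forms \eqref{NC},
\begin{equation}\label{model}
\cE(w)-\tfrac12\cQ(w)=o(\|w\|_A^2)+\begin{cases}\cN(w)&\text{for the bar,}\\\cN(w)+\cC(w)&\text{for the dipole.}\end{cases}
\end{equation}
In particular,
\begin{equation}\label{garding}
\cE(w)\ge\tfrac12\|w\|_A^2-C\|w\|^2 .
\end{equation}

\subsection{Even perturbations}

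Write an even $w$ as $\alpha\cos y+\beta\cos x+w^\sharp$ for the bar, and as $\alpha\psi_0+\beta e+w^\sharp$ for the dipole. At a limit state,
\[
g:=\gamma(\psi)=(A-1)\psi=-\ep b\cos x+(A-1)\varphi .
\]
For the bar, \eqref{barest} therefore gives
\begin{equation}\label{wg}
\ip wg=-m_0\ell^5\beta+o(\ell^5)\qquad\text{if }\|w\|=1\text{ and }\|w^\sharp\|\lesssim\ell^{3/2}.
\end{equation}
For the dipole $\ip ge=\ep b/4$, so \eqref{key} and \eqref{dipest} give
\begin{equation}\label{sign}
\int\gamma'e^2=m_1d+o(\sqrt\ep).
\end{equation}
This is negative because we chose the branch $d<0$.

\begin{Lemma}\label{arnold}
At a limit state with $\ep$ small, $\cQ(w)>0$ for every nonzero even $w\in L^2$ with $Pw=0$. For the dipole, moreover, $\cQ(w)>0$ eventually along any sequence of even $w$ with $\ep\to0$, $\|w\|=1$ and $\ip w\psi\to0$.
\end{Lemma}

\begin{proof}
Suppose that $\|w\|=1$ and $\cQ(w)\le0$ along a sequence $\ep\to0$. Under either hypothesis $\ip w\psi\to0$, so $\alpha\to0$.

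For the bar, Lemma \ref{est} gives $\cQ(w)\ge\frac14\|w^\sharp\|^2-C\ell^3$. Thus $\|w^\sharp\|\lesssim\ell^{3/2}$. Since $\ip wg=0$, \eqref{wg} gives $\beta\to0$, a contradiction.

For the dipole, $\|\gamma'\|_\infty=o(1)$ gives $w^\sharp\to0$, so $|\beta|\to2$. Expand $|w|^2$ and use $\|\gamma'(\psi)\|\lesssim\sqrt\ep$ for the cross terms. The result is
\[
\cQ(w)\ge\tfrac14\|w^\sharp\|^2-|\beta|^2\int\gamma'e^2-o(\sqrt\ep),
\]
which is positive by \eqref{sign}.
\end{proof}

The next lemma says that an insufficiently damped eigenvalue must live either on the viscous time scale or on the Euler time scale.

\begin{Lemma}\label{alt}
Fix a small $\ep$. Suppose that, along a sequence $R\to\infty$, $L$ has even eigenfunctions with eigenvalues in $\Re\mu\ge-1/2$. Then at some limit state there is an even $w\in H^1$ with $\|w\|=1$ that satisfies one of the following.
\begin{itemize}
\item[(S)] The function $k$ is a function of $\psi$, and for some $\mu$ with $\Re\mu\ge-1/2$ and all $\zeta=Z(\psi)\in H^1$,
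\begin{equation}\label{slow}
(k,\zeta)_A+(\mu+1)\ip w\zeta+\int(\vartheta p+\gamma'\nabla p\cdot\nabla\psi)\,\overline{Z'(\psi)}=0 .
\end{equation}
\item[(F)] We have $Pw=0$, $\|w\|_A\lesssim1$, and $\rmi\Omega w+\{\psi,k\}=0$ for some real $\Omega\ne0$. Moreover $\cN(w)\le o(1)$ for the bar, and $\cN(w)+\cC(w)\le o(1)$ for the dipole.
\end{itemize}
\end{Lemma}

\begin{proof}
Normalize the eigenfunctions in $L^2$. By \eqref{energy} and \eqref{garding}, $\|w\|_A^2\lesssim1+|\mu|$. Since $\{\psi,\chi\}=\cos y-A\omega$, testing $Lw=\mu w$ with a smooth function of $\psi$ gives
\begin{equation}\label{test}
\mu\ip w{Z(\psi)}+(w,Z(\psi))_A=\int p\,\overline{Z'(\psi)}\,(\cos y-A\omega).
\end{equation}

Suppose that $\mu$ is bounded. Then $w$ converges weakly in $H^1$ and strongly in $L^2$. Dividing the eigenvalue equation by $R$ gives $\{\psi,k\}=0$ in the limit. In \eqref{test}, $\cos y-A\omega$ converges weakly to $S$. Substitute $w=k+p+\gamma'p$ in the second term and use \eqref{ids}. The terms with $\gamma''$ cancel, and \eqref{slow} follows for smooth $Z$. By \eqref{common} and the Cauchy--Schwarz inequality,
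\begin{equation}\label{rem}
\Bigl|\int\vartheta p\overline{Z'}\Bigr|\lesssim\ell^{3/2}\|\zeta\|_A,\qquad\Bigl|\int\gamma'\overline{Z'}\,\nabla p\cdot\nabla\psi\Bigr|\lesssim\|\gamma'\|_\infty\|\zeta\|_A .
\end{equation}
So \eqref{slow} extends to all $\zeta$ by density.

Suppose that $|\mu|\to\infty$. By \eqref{test}, the weak $L^2$ limit of $w$ is annihilated by $P$. If $\lim\cQ(w)\le0$, then $\ip wp\gtrsim1$, so this limit is nonzero. It has $\cQ\le0$ by lower semicontinuity, contrary to Lemma \ref{arnold}. Hence $\lim\cQ(w)>0$. Now \eqref{energy} and \eqref{garding} show that $\Re\mu$ is bounded and $\|w\|_A\lesssim1$. So $w$ converges strongly in $L^2$. Dividing the eigenvalue equation by $R$ shows that $\mu/R$ is bounded, and that its limit $\rmi\Omega$ satisfies $\rmi\Omega w+\{\psi,k\}=0$. If $\Omega=0$, then $h$ is a function of $\psi$ and $\cQ(w)=\ip{Pw}h=0$, which is impossible. The last assertion of (F) follows from $\cE-\cQ/2\le0$, \eqref{model} and weak lower semicontinuity.
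\end{proof}

\begin{Proposition}\label{even}
For small $\ep$ and $R\ge R_0(\ep)$, $L$ has no even eigenfunction with $\Re\mu\ge-1/2$, at the bar or at the dipole.
\end{Proposition}

\begin{proof}
Otherwise (S) or (F) holds along a sequence $\ep\to0$. We exclude the four cases in turn.

\emph{The bar, case (S).} Take $\zeta=k$ in \eqref{slow}. By \eqref{rem} and Lemma \ref{est},
\[
(\mu+1)\ip wk=-\|k\|_A^2+O(\ell^{3/2}\|k\|_A),\qquad\ip wk=\ip{w^\sharp}{(1-A^{-1})w^\sharp}+O(\ell^3+\ell^2\|w^\sharp\|).
\]
Also $k=(1-A^{-1})w^\sharp+O(\ell^2)$ in $L^2$. If $\|w^\sharp\|/\ell^{3/2}\to\infty$, then the argument of $\mu+1$ tends to $\pi$, which is impossible. So $\|w^\sharp\|+\|k\|\lesssim\ell^{3/2}$. Taking $\zeta=\psi$ now gives $\alpha\to0$. Thus $|\beta|\to\sqrt2$, and $p=\beta\cos x+o(1)$ uniformly.

Next take $\zeta=g$. Since $g=-Gv=(1-A^{-1})v$, we have $(k,g)_A=-\ip kv=-\ip wg+\int\gamma'pv$. If $\Gamma$ is a primitive of $\gamma'^2$, equation \eqref{slow} becomes
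\begin{equation}\label{star}
\mu\ip wg+\int w\,\Gamma(\psi)+\int(2v+\gamma'\omega)\gamma'p=0 .
\end{equation}
The middle term is $O(\ell^6)$. Evaluate the last term with \eqref{gb}, \eqref{ZB} and dominated convergence. The two layers contribute equally, and the result is
\[
-\frac{\beta\ell^5}{2\pi^2}\int_0^\infty(2nI_2'-n^2I_1')\,dE+o(\ell^5).
\]
On $\{H=E\}$ we have $\hat y^2=2(E-1+\cos x)$, so $I_j=2(E-1)I_j'+2I_{j+1}'$. With $W=I_1^2/I_0$, this yields
\[
2nI_2'-n^2I_1'=\tfrac12W-(E-1)W' .
\]
The integral of the right side is $\frac32\int W\,dE$. So the last term of \eqref{star} is $-\frac32m_0\beta\ell^5+o(\ell^5)$. By \eqref{wg}, $\mu\to-3/2$, a contradiction.

\emph{The bar, case (F).} Here $w^\sharp\to0$ in $H^1$, and $\ip w\psi=0$ gives $\alpha\to0$. The integral of $w$ over $\{\psi>s_+-b\}$ vanishes. This set lies in a strip $|y|\lesssim\ell$, so by the trace theorem $w^\sharp$ contributes $o(\ell)$. The integral of $\cos x$ over the set is comparable to $\ell$, since $I_1(1)>0$. Hence $\beta\to0$, a contradiction.

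\emph{The dipole, case (S).} Taking $\zeta=\psi$ in \eqref{slow} gives
\begin{equation}\label{amp}
(\mu+1)\ip w\psi=-\ip k{A\psi}+\ip pe+o(1)=O(1).
\end{equation}
If $|\mu|\to\infty$, then $\cQ(w)>0$ by Lemma \ref{arnold}. If $\mu$ is bounded, we use $\cQ(w)\ge-o(1)$. Either way $\Re(\mu+1)\cQ(w)\ge-o(1)$. Write $h=Z(\psi)$ and take $\zeta=h$. By \eqref{common} and \eqref{rem},
\begin{equation}\label{dipen}
\|h\|_A^2+\Re\int\vartheta p\overline{Z'}\le o(1+\|h\|_A^2).
\end{equation}
So $h$ is bounded in $H^1$, and converges in $L^2$ to a function of $\psi_0$. Consequently $w-\beta e$ converges in $L^2$, and $p-\beta e$ converges uniformly, to symmetric functions.

It follows that $\oint\vartheta p+\beta\oint e^2\to0$ on regular levels. By \eqref{common} the convergence also holds in $L^2(ds/D)$. With \eqref{key}, this gives
\[
\int\vartheta p\overline{Z'}=-\beta\int\overline{Z'}e^2+o(1)=-\beta d^{-1}\overline{\ip he}+o(1).
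\]
Any weak $L^2$ limit of $\gamma'(\psi)/\sqrt\ep$ is a function of $\psi_0$, and hence symmetric. Therefore \eqref{sign} gives
\[
\ip he=O(\ep)-\int\frac{\gamma'}{F'}we=-\beta m_1d+o(\sqrt\ep).
\]
Inequality \eqref{dipen} now reads $\|h\|_A^2+m_1|\beta|^2\le o(1)$. So $w^\sharp\to0$ and $\beta\to0$. Then \eqref{amp} gives $\alpha\to0$, a contradiction.

\emph{The dipole, case (F).} The frequencies $\Omega$ are bounded, and $w$ converges weakly in $H^1$ to some $w_0$ with $\|w_0\|=1$ and $\cN(w_0)+\cC(w_0)\le0$. By Proposition \ref{square}(a), $\Omega\to0$. Hence $(1-A_0^{-1})w_0$ is a function of $\psi_0$, while $P_0w_0=0$. So $w_0$ is low and orthogonal to $\psi_0$. Thus $p$ converges uniformly to a nonzero multiple of $e$, and
\begin{equation}\label{jump}
|p(z_1)-p(z_2)|\gtrsim1 .
\end{equation}

We contradict this by means of a resonance near the separatrix. In the cell around the maximum, $z\mapsto-z$ is the shift by the half period $t_z/2$. Integrate $\{\psi,k\}+\rmi\Omega k=-\rmi\Omega F'p$ along the flow. Since $k$ is even, we get, almost everywhere in the cell,
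\[
\bigl(\exp(\rmi\Omega t_z/2)-1\bigr)k(z)=-\rmi\Omega F'(\psi(z))\int_0^{t_z/2}\exp(\rmi\Omega t)\,p(\Phi_tz)\,dt .
\]
The period is bounded at the center and tends to infinity at the boundary of the cell. So there is a level on which $t_z/2=2\pi/|\Omega|$. The right side is continuous, and it must vanish on this level. Otherwise $|k|$ would be bounded below by a multiple of the inverse distance to the level, and $k\notin L^2$.

As $\ep\to0$, this level tends to $0$ by \eqref{geo}. Fix small discs about $z_1$ and $z_2$, and start the half orbit outside them. It crosses each disc once, during time intervals $\mathcal I_1,\mathcal I_2$ whose lengths tend to infinity. It spends time $O(1)$ outside the discs, and time $O(1)$ in each dyadic annulus inside them. As $p$ is bounded in $C^{1/2}$,
\[
0=\int_0^{2\pi/|\Omega|}\exp(\rmi\Omega t)\bigl(p(\Phi_tz)-p(z_1)\bigr)dt=\bigl(p(z_2)-p(z_1)\bigr)\int_{\mathcal I_2}\exp(\rmi\Omega t)\,dt+O(1).
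\]
The last integral has modulus $\gtrsim\min(|\mathcal I_1|,|\mathcal I_2|)\to\infty$. This contradicts \eqref{jump}.
\end{proof}

\subsection{Odd perturbations}

The odd perturbations include the translations. Differentiating the steady equation gives $L\partial_x\omega=0$ and $L\partial_y\omega=\sin y$.

\begin{Proposition}\label{odd}
Let $\ep$ be small and $R\ge R_0(\ep)$. At the bar or the dipole, suppose that $w\in H^2$ is odd, $\Re\mu\ge-1/2$ and $(\mu-L)w\in\mathbb C\,\partial_x\omega$. Then $w\in\mathbb C\,\partial_x\omega$.
\end{Proposition}

\begin{proof}
Subtract $x_0\partial_x\omega+y_0\partial_y\omega$ from $w$, with constants to be chosen, and call the difference $w$ again. Let $f=\sin y+a^{-1}\partial_y\omega=a^{-1}\partial_yA\varphi$. This function is high, and $\|f\|=o(1)$. Then, for some $c\in\mathbb C^2$,
\begin{equation}\label{mod}
(\mu-L)w=y_0f+R\,c\cdot\nabla\omega,\qquad Rc_2=-(\mu+a^{-1})y_0 .
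\end{equation}
As $a^{-1}\ge1-o(1)$, we have $(1+|\mu|)|y_0|\lesssim R|c_2|$. It suffices to prove that $w=0$ and $c=0$. Since $\nabla\omega=F'\nabla\psi+\nabla\chi/R$ and $\ip{\nabla\omega}p=\ip{\nabla\psi}w$,
\begin{equation}\label{trans}
R\ip{c\cdot\nabla\omega}h=\ip{c\cdot\nabla\chi}{w/F'}=O(|c|\,\|\chi\|\,\|w\|_A).
\end{equation}

\emph{The bar.} Let $\theta\ge0$ be a nonzero even smooth function supported in $(-1/2,1/2)$. For $|y|\le\pi$ put
\[
\zeta_1=\theta(y/\ell)\sin x,\qquad\zeta_2=\sgn(y)\,\theta(\psi).
\]
Then $\{\psi,\zeta_2\}=0$, and
\[
|\ip{\partial_x\omega}{\zeta_1}|\asymp\ell^3,\qquad|\ip{\partial_y\omega}{\zeta_2}|\asymp1,\qquad\ip{\partial_x\omega}{\zeta_2}=R^{-1}\ip{\partial_x\chi}{\zeta_2}=O(\ell/R).
\]
So for large $R$ we can choose $x_0,y_0$ to make $w$ orthogonal to $\zeta_1$ and $\zeta_2$. Write $w=\alpha\sin y+\beta\sin x+w^\sharp$. The first orthogonality condition, with the trace theorem or with Cauchy--Schwarz, gives $|\beta|\lesssim\min(\|w^\sharp\|_A,\ell^{-1/2}\|w^\sharp\|)$. Since $\ip{\sin x}{\zeta_2}=O(\ell^2)$, the second gives $|\alpha|\lesssim\|w^\sharp\|$. Hence
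\begin{equation}\label{coer}
\cN(w)\gtrsim\|w\|_A^2,\qquad\cQ(w)\ge\tfrac13\|w^\sharp\|^2-C\ell^2\|w\|^2\ge0 .
\end{equation}

We claim that $|\ip{\{\psi,k\}}{\zeta_1}|\lesssim\ell^{5/2}\|w\|_A$. For the part $\psi-a\cos y$, which is $O(\ell^2)$ in $C^1$, this follows from $\|\zeta_1\|\lesssim\ell^{1/2}$. The part $a\cos y$ contributes $a\int k\,\theta(y/\ell)\sin y\cos x$. Here $\theta(y/\ell)\sin y$ has a primitive of size $O(\ell^2)$ supported in $|y|\le\ell$, so one integration by parts proves the claim.

Test \eqref{mod} with $\zeta_2$ and with $\zeta_1$. The term $\mu w$ drops out both times, and we find
\[
R|c_2|\lesssim\|w\|_A+\ell|c_1|,\qquad\ell^3|c_1|\lesssim(\ell^{5/2}+C_\ep R^{-1})\|w\|_A+|c_2| .
\]
For large $R$ it follows that $|c|\lesssim\ell^{-1/2}\|w\|_A$ and $|y_0|\lesssim\|w\|_A$. Now test with $h$. By \eqref{energy}, \eqref{model}, \eqref{coer} and \eqref{trans},
\[
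\|w\|_A^2\lesssim\Re\mu\,\cQ(w)+\cE(w)\lesssim(\|f\|+\ell^{1/2})\|w\|_A^2 .
\]
Thus $w=0$ and $c=0$.

\emph{The dipole.} The operator $L$ commutes with $\cT$, while $\cT\partial_x\omega=-\partial_x\omega$ and $\cT\partial_y\omega=\partial_y\omega$. We treat the two eigenspaces of $\cT$ separately, so that $c_1y_0=0$. Choose $x_0,y_0$ to make $w$ high. Now $y_0$ may be as large as $R\|w\|$, and we need a corrector for $f$. We shall find $\eta_*$ and $f_*$ with
\begin{equation}\label{corr}
f=\{\psi,\eta_*\}+R^{-1}f_*,\qquad\|\eta_*\|_{H^1}=o(1),\qquad\|f_*\|_{H^{-1}}\lesssim1,\qquad R\ip{\partial_y\psi}{\eta_*}=o(1).
\end{equation}

Let a check denote reflection in $y$. The function $\psi-\check\psi$ is odd in each variable, hence high, and
\[
A(\psi-\check\psi)=F(\psi)-F(\check\psi)+R^{-1}(\chi-\check\chi).
\]
Since $F'=1+o(1)$, the function $\Psi=(\psi+\check\psi)/2$ satisfies $\|\psi-\Psi\|_{H^2}\lesssim1/R$. It is of type D, is even in each variable, and has the same critical values as $\psi$. By \eqref{dipest} and Hardy's inequality, $\Psi_y/\sin y=-a+O(\sqrt\ep)$ in $W^{1,4}$. Define
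\[
q=\frac{\sin y}{\Psi_y}+\frac{F'(\Psi)}a .
\]
The bounds on the profile $\gamma$ in Lemma \ref{est} and its proof give $\|q\|_\infty\lesssim\sqrt\ep|\log\ep|$ and $\|\nabla q\|_{L^{5/2}}=o(1)$.

On $[0,\pi]^2$ the function $\Psi$ decreases in $y$. Let $y(x,s)$ be the point of $[0,\pi]$ at which $\Psi(x,\cdot)$ is closest to $s$, and put $N(x,s)=\int_0^xq(x',y(x',s))\,dx'$. Since $dx=\Psi_y\,dt$ along orbits, $|\partial_sN|\lesssim\oint_{\Psi=s}|q_y|$. As $d<0$, we have $s_1-s_2\asymp\sqrt\ep$. Let $\theta(s)$ equal $0$ for $s\ge s_1$, equal $1$ for $s\le s_2$, and be affine in between. Set
\[
\eta_*=N(x,\Psi)-\theta(\Psi)N(\pi,\Psi)\qquad\text{on }[0,\pi]^2 .
\]
This vanishes on $x=0$, where $\Psi\ge s_1$, and on $x=\pi$, where $\Psi\le s_2$. Extend it oddly in $x$ and evenly in $y$. By \eqref{geo},
\[
\|\eta_*\|_{H^1}\lesssim\|q_y\|_{L^{5/2}}+\|q\|_\infty(s_1-s_2)^{-1/2}=o(1).
\]
Also $\{\Psi,\eta_*\}=\Psi_yq=\sin y+a^{-1}\partial_yF(\Psi)$. So the identity in \eqref{corr} holds with
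\[
f_*=a^{-1}R\,\partial_y\bigl(\omega-F(\Psi)\bigr)-R\{\psi-\Psi,\eta_*\},
\]
which is bounded in $H^{-1}$. Finally $\ip{\partial_y\Psi}{\eta_*}=0$ by parity. This proves \eqref{corr}.

Suppose now that the proposition fails along a sequence with $\ep\to0$ and $R\ge R_0(\ep)\to\infty$. Normalize so that $\|w\|+|c|=1$. Put $y_1=y_0/R$, so that $(1+|\mu|)|y_1|\lesssim1$. Equation \eqref{mod} becomes
\begin{equation}\label{mod2}
\mu w+Aw+\{p,\chi\}+R\{\psi,k-y_1\eta_*\}=y_1f_*+R\,c\cdot\nabla\omega .
\end{equation}
Test with $(k-y_1\eta_*)/F'$ and take the real part, which removes the transport term. Since $c_1y_1=0$, \eqref{corr} gives $R\ip{c\cdot\nabla\omega}{y_1\eta_*/F'}=o(1)$. The other terms that contain $\eta_*$ are $o(1+\|w\|_A)$. By \eqref{trans},
\begin{equation}\label{odden}
\Re\mu\,\cQ(w)+\cE(w)=\Re\ip{c\cdot\nabla\chi}{w/F'}+O(|y_1|\,\|w\|_A)+o(1+\|w\|_A).
\end{equation}
As $w$ is high, $\cQ(w)\asymp\|w\|^2$. So $w$ is bounded in $H^1$ by \eqref{garding}. Let $w_0$ be its weak limit, let $h_0=(1-A_0^{-1})w_0$, and write $c$ also for the limit of $c$.

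Divide \eqref{mod2} by $R$. Its low part shows that $c\cdot\nabla\psi_0$ is the low part of $\cD h_0$. By the normalization, $w_0\ne0$. Hence $\mu/R$ is bounded by \eqref{mod2}, and $\Re\mu$ is bounded by \eqref{odden}. So $\mu/R\to\rmi\Omega$ with $\Omega$ real, and $\rmi\Omega w_0+\cD h_0=c\cdot\nabla\psi_0$. Proposition \ref{square}(b) gives $\Omega\ne0$, and therefore $y_1\to0$. Passing to the limit in \eqref{odden} with \eqref{model}, we obtain
\[
\cN(w_0)+\cC(w_0)\le|\ip{c\cdot\nabla\chi_0}{w_0}| .
\]
This contradicts Proposition \ref{square}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The spectrum of $L$ consists of eigenvalues, and $L$ preserves parity. By Propositions \ref{even} and \ref{odd}, every eigenfunction with $\Re\mu\ge-1/2$ is a multiple of $\partial_x\omega$, which is nonzero because $b\ne0$. Proposition \ref{odd} with $\mu=0$ also shows that $Lw=\partial_x\omega$ has no solution. The linearization of \eqref{NS} is $\nu L$, so (ii) follows with $\nu_0=(\delta R_0)^{-1}$.

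For (iii) we use the generalized principle of linearized stability \cite[Theorem 2.1]{PSZ}, in the following form. Let the nonlinearity in $\partial_t\omega+A\omega=\mathcal F(\omega)$ be $C^1$ from $H^1$ to $L^2$. Let an equilibrium lie on a $C^1$ manifold of equilibria in $H^2$ whose tangent space is the kernel of the linearization. Suppose that the eigenvalue $0$ is semisimple and that the rest of the spectrum has negative real part. Then the equilibrium is stable in $H^1$, and every nearby solution converges exponentially to a point of the manifold. By (ii), this applies to the circles of $x$-translates of $\omega_B$ and $\omega_D$.
\end{proof}

\section{Appendix}

\noindent\textit{Proof of Proposition \ref{square}(b).} We use the notation of \S\ref{S:sym}. Let $\tilde X=\sum_{n\ge1}(-1)^{n+1}n^{-1}\sin2nX$ be the representative of $X$ modulo $\pi$ in $(-\pi/2,\pi/2)$, and define $\tilde Y$ likewise. Both functions are odd and high. They jump only across separatrices, to which the flow is tangent. So, as distributions,
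\[
\cD\tilde X=\tfrac14(\sin x-\sin y),\qquad\cD\tilde Y=-\tfrac14(\sin x+\sin y).
\]
If $\Omega=0$, then $h$ differs from a combination of $\tilde X$ and $\tilde Y$ by an odd first integral. Every regular orbit is invariant under $z\mapsto-z$, so this first integral vanishes. No nonzero combination of $\tilde X$ and $\tilde Y$ lies in $H^1$. Hence $h=0$ and $w=0$, a contradiction. So $\Omega\ne0$.

\emph{The translation term.} Let $w_n^X$ and $w_n^Y$ be the coefficients of $\sin2nX$ and $\sin2nY$ in $w$. Testing the equation with $\tilde X$ and $\tilde Y$ gives $\sum(-1)^nw_n^X/n=\sum(-1)^nw_n^Y/n=0$. Put $N_X^2=\sum_{n\ge2}n^2|w_n^X|^2$. Using these relations to eliminate $w_1^X$, we get
\[
|w_1^X|\le\Bigl(\frac{\pi^4}{90}-1\Bigr)^{1/2}N_X\le0.29N_X,\qquad\Bigl|\sum_{n\ge1}(-1)^nw_n^X\Bigr|\le\Bigl(\frac{\pi^2}6-1\Bigr)^{1/2}N_X\le0.81N_X,
\]
and likewise for $Y$. The low part of the equation gives $c\cdot\nabla=\pm\frac14w_1^X\partial_Y\pm\frac14w_1^Y\partial_X$. Also
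\begin{equation}\label{tan}
\partial_X\log|\cos X|=2\sum_{n\ge1}(-1)^n\sin2nX .
\end{equation}

Expand $p=\sum p_{jm}\exp(\rmi jX+\rmi mY)$. The sum runs over $j\equiv m\pmod2$ with $\lambda_{jm}=(j^2+m^2)/2\ge2$. Then
\[
\cN(w)=\sum W_{jm}|p_{jm}|^2,\qquad W_{jm}=\lambda_{jm}(\lambda_{jm}-1)(\lambda_{jm}-\tfrac12).
\]
The mode $\sin2nX$ contributes at least $(n^2-\frac34)|w_n^X|^2$. So $N_X^2+N_Y^2\le\frac{16}{13}\cN(w)$, and
\begin{equation}\label{A1}
|\ip{c\cdot\nabla\chi_0}w|\le\tfrac14(0.29)(0.81)\cdot2N_XN_Y\le0.08\,\cN(w).
\end{equation}

\emph{The form $\cC$.} By density we may assume that $w$ is a high trigonometric polynomial. We have $\{f,g\}=\frac12(f_Xg_Y-f_Yg_X)$ and $h_{jm}=(\lambda_{jm}-1)p_{jm}$. Using \eqref{tan} and symmetrizing in $j,j'$ gives
\[
\Re\int\log|\cos X|\,\{\bar h,p\}=-\sum_m\frac m4\sum_{j,j'}(-1)^{(j-j')/2}\sgn(j-j')(\lambda_{jm}-\lambda_{j'm})\bar p_{jm}p_{j'm}.
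\]
Fix $m\ne0$. In the variables $W_{jm}^{1/2}p_{jm}$, the $m$th term is given by a real symmetric matrix $M_m$. The substitution $j\mapsto-j$ turns $M_m$ into $-M_m$, so its spectrum is symmetric about $0$. Hence $\|M_m\|^2$ is at most half the square of its Hilbert--Schmidt norm. Since $(\lambda-\lambda')^2\le(\lambda-1)^2+(\lambda'-1)^2$ for $\lambda,\lambda'\ge1$, we obtain
\[
\|M_m\|^2\le\frac{m^2}{16}\,\Sigma_m\sum_j\frac1{W_{jm}},\qquad\Sigma_m:=\sum_j\frac1{\lambda_{jm}}\le\frac{\pi\coth\pi}{|m|}\le\frac{3.16}{|m|}.
\]
Here we used that the sum of $1/\lambda_{jm}$ over all $j\equiv m$ equals $(\pi/m)\coth(\pi m/2)$ for even $m$, and $(\pi/m)\tanh(\pi m/2)$ for odd $m$.

If $|m|\ne2$, then every $\lambda_{jm}$ that occurs is at least $5$. So $W_{jm}\ge18\lambda_{jm}$ and $\|M_m\|\le0.19$. If $|m|=2$, then $W_{0m}=3$, and $W_{jm}\ge10.5\lambda_{jm}$ for $j\ne0$. So
\[
\|M_m\|^2\le\frac14\,(1.58)\Bigl(\frac13+\frac{1.08}{10.5}\Bigr)<0.42^2 .
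\]
The term with $\log|\cos Y|$ is treated in the same way. Thus $|\cC(w)|\le0.84\,\cN(w)$. Together with \eqref{A1} and $\cN(w)>0$, this proves (b). \qed

\end{document}
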